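\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\G{\Gamma}
\def\St{{\rm St}}
\def\SL{{\rm SL}}
\def\FP{{\rm FP}}
\def\Hom{{\rm Hom}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Finitely presented groups with laws]{Finitely Presented, Residually Finite Groups that Satisfy Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct finitely presented, residually finite groups that satisfy a non-trivial law but are not virtually solvable. Finitely generated groups of this kind were found by de Cornulier and Mann. For each prime $p$ we give an example that is residually a finite $p$-group and satisfies $[x,y]^{p^5}=1$. It is an extension of a locally finite group by $\Z^2$, and no extension by $\Z$ will serve. A second family is built from the direct powers of an arbitrary finite superperfect group. Both families come from a criterion for finite presentability that carries Baumslag's construction of finitely presented metabelian groups over to a non-solvable setting.
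\end{abstract}

\maketitle

\section{Introduction}

By the Tits alternative \cite{tits}, a finitely generated linear group that satisfies a non-trivial law is virtually solvable. Finitely generated linear groups are residually finite, and for some laws this weaker property is already enough: Zelmanov \cite{zel1} proved that a finitely generated, residually finite group satisfying $x^n=1$ is finite. For general laws it is not enough. De Cornulier and Mann \cite{CM} constructed finitely generated groups that satisfy a law and are residually finite, even residually-$p$, without being virtually solvable. This leaves the finitely presented case:

\smallskip
{\em Must a finitely presented, residually finite group that satisfies a non-trivial law be virtually solvable?}
\smallskip

As far as we know, this question has remained open. The finitely presented groups of Ol'shanskii and Sapir \cite{OS} satisfy a law $[x,y]^n=1$ and are not even amenable, but they contain infinite, finitely generated groups of finite exponent, so they are not residually finite. The groups of Kharlampovich, Myasnikov and Sapir \cite{KMS} satisfy all of the hypotheses and can have very hard word problems, but they are solvable. The recent construction of an infinite, finitely presented, residually finite $2$-group \cite{OAI} shows that the Tits alternative fails among finitely presented, residually finite groups. However, another theorem of Zelmanov \cite{zel2} implies that no such $2$-group satisfies a law.

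In this article we answer the question in the negative. Our groups are split extensions of locally finite groups by free abelian groups, and they are quite explicit.

The model for them is the finitely presented metabelian group of Baumslag \cite{baum} and Remeslennikov \cite{rem}. There, a single commutation relation is propagated by an action of $\Z^2$ until it holds for every pair in an infinite set of generators. This succeeds because an abelian group can be defined by relations that involve only two generators at a time. We shall see that this feature is all that is needed, and that it is shared by some groups of finite exponent that are far from solvable.

\subsection{The groups $\G_p$}
Let $p$ be a prime and let $M=\F_p[t,t^{-1},(t-1)^{-1}]$. The units $t$ and $t-1$ generate a group $Q\cong\Z^2$, which acts on $M$ by multiplication. Now form the group algebra $\F_p[M]$ of the {\em additive} group of $M$. The action of $Q$ extends to this algebra, and from there to its Steinberg group $\St_5(\F_p[M])$. We define
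\[
\G_p = K\rtimes Q_0\ <\ \St_5(\F_p[M])\rtimes Q,
\]
where $K$ is the kernel of the map $\St_5(\F_p[M])\to\St_5(\F_p)$ induced by augmentation, and $Q_0\cong\Z^2$ is the subgroup of $(p^2-1)$-th powers in $Q$.

\begin{theorem}\label{t:main}
For every prime $p$,
\begin{enumerate}
\item $\G_p$ is finitely presented;
\item $\G_p$ is residually a finite $p$-group;
\item $K$ is locally finite, of exponent dividing $p^5$, and so $\G_p$ satisfies the law $[x,y]^{p^5}=1$;
\item $\G_p$ is not virtually solvable.
\end{enumerate}
\end{theorem}

The pro-$p$ completion of $\G_p$ contains $\G_p$ and inherits both the presentation and the law.

\begin{corollary}
For every prime $p$ there is a finitely presented pro-$p$ group that satisfies a non-trivial law and is not virtually solvable.
\end{corollary}

\subsection{Examples built from direct powers}
The presentations in our second family can be written in one line. Let $X$ be the compact group $\Hom(M,\F_3)$, where now $M=\F_3[t,(t^3-t)^{-1}]$. The units $t,\,t-1,\,t-2$ give an action of $\Z^3$ on $X$. For a group $A$, let $C(X,A)$ be the group of locally constant functions $X\to A$, and define
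\[
W(A)=C(X,A)\rtimes\Z^3.
\]
Recall that $A$ is {\em superperfect} if $H_1(A,\Z)=H_2(A,\Z)=0$.

\begin{theorem}\label{t:powers}
Let $A$ be a non-trivial finitely presented group.
\begin{enumerate}
\item $W(A)$ is finitely presented if and only if $A$ is superperfect.
\item If $A$ is residually finite, then so is $W(A)$.
\item If $A$ satisfies a non-trivial law, then so does $W(A)$. If $A$ has exponent $e$, then $W(A)$ satisfies $[x,y]^e=1$.
\item If $A$ is perfect, then $W(A)$ is not virtually solvable.
\end{enumerate}
\end{theorem}

When $A$ is superperfect, $W(A)$ is obtained from the group $A^{27}$ of all $A$-valued functions of $(x_0,x_1,x_2)\in\F_3^3$ by adjoining commuting letters $s_0,s_1,s_2$ with the relations
\begin{equation}\label{e:explicit}
s_\alpha\ g(x_0,x_1)\ s_\alpha^{-1}= g(x_1-\alpha x_0,\ x_2-\alpha x_1)
\end{equation}
for $\alpha\in\F_3$ and $g:\F_3^2\to A$. Taking $A=\SL_2(\F_5)$, we get a finitely presented, residually finite group that satisfies $[x,y]^{60}=1$ and contains every finite direct power of $\SL_2(\F_5)$.

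\subsection{A criterion for finite presentability}
In each of these constructions, a functor $\Phi$ from $\F_p$-vector spaces to groups is evaluated on a module of the following form. For $1\le k\le p$, let $q_1,\dots,q_k$ be the polynomials $t,\,t-1,\dots,t-(k-1)$, and put
\[
M_k=\F_p[t,q_1^{-1},\dots,q_k^{-1}],\qquad Q_k=\langle q_1,\dots,q_k\rangle<M_k^\times .
\]
Then $Q_k\cong\Z^k$ acts on $M_k$, hence on $\Phi(M_k)$. We say that $\Phi$ is {\em $k$-local} if, for every basis of $V$, the group $\Phi(V)$ can be presented so that each generator and each relation involves at most $k$ basis vectors; the precise formulation is Definition \ref{d:local}.

\begin{theorem}\label{t:general}
Let $1\le k\le p$ and let $\Phi$ be a $k$-local functor from $\F_p$-vector spaces to groups.
\begin{enumerate}
\item If $\Phi(\F_p^k)$ is finitely presented, then so is $\Phi(M_k)\rtimes Q_k$.
\item If $\Phi(V)$ is residually finite for all finite $V$, then so is $\Phi(M_k)\rtimes Q_k$.
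\end{enumerate}
\end{theorem}

The functor $\Phi(V)=V$ is $2$-local. It gives the characteristic $p$ version of the Baumslag--Remeslennikov group when $k=2$, and the groups studied in \cite{BNW} when $k$ is larger.

Section \ref{s:prelim} contains what we need about Steinberg groups and local functors. Theorem \ref{t:general} is proved in Section \ref{s:criterion}, Theorem \ref{t:main} in Section \ref{s:main}, and Theorem \ref{t:powers} in Section \ref{s:powers}. In the last section we show that the quotient $\Z^2$ in Theorem \ref{t:main} is as small as possible, and we record some questions.

\section{Preliminaries}\label{s:prelim}

Our commutator convention is $[a,b]=aba^{-1}b^{-1}$. Homology has integer coefficients, and vector spaces are over $\F_p$.

\subsection{Steinberg groups}
Let $R$ be a ring with identity and let $n\ge 3$. The Steinberg group $\St_n(R)$ has generators $x_{ij}(a)$, where $a\in R$ and $1\le i\neq j\le n$, and relations
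\begin{align*}
x_{ij}(a)x_{ij}(b)&=x_{ij}(a+b),\\
[x_{ij}(a),x_{kl}(b)]&=1 &&\text{if } j\neq k \text{ and } i\neq l,\\
[x_{ij}(a),x_{jk}(b)]&=x_{ik}(ab) &&\text{if } i,j,k \text{ are distinct}.
\end{align*}
It is functorial in $R$. If $R$ is commutative, then sending $x_{ij}(a)$ to the corresponding elementary matrix defines a homomorphism to $\SL_n(R)$; in particular $x_{ij}(a)\ne 1$ when $a\neq 0$. The kernel of this homomorphism is denoted $K_2(n,R)$. Each pair of units $u,v\in R^\times$ determines a {\em Steinberg symbol} $\{u,v\}\in K_2(n,R)$. The symbols are central in $\St_n(R)$, natural in $R$, and multiplicative in each variable \cite[\S 9]{milnor}. We need one further result from $K$-theory.

\begin{theorem}[Stein \cite{stein}]\label{t:stein}
If $R$ is a commutative local ring and $n\ge 3$, then $K_2(n,R)$ is generated by Steinberg symbols.
\end{theorem}

\subsection{Local functors}
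Let $\Phi$ be a covariant functor from vector spaces and linear maps to groups. An injective linear map has a left inverse, so $\Phi$ takes it to an injective homomorphism. For $U\le V$ we may therefore regard $\Phi(U)$ as a subgroup of $\Phi(V)$, and this subgroup is a retract. For a subset $S\subseteq V$ we write $\Phi[S]$ for the value of $\Phi$ on the span of $S$.

\begin{definition}\label{d:local}
The functor $\Phi$ is {\em $k$-local} if each $\Phi(V)$ is the union of the subgroups $\Phi(U)$ with $U\le V$ finite, and the following conditions hold for every basis $B$ of every finite vector space $V$.
\begin{enumerate}
\item[(L1)] The subgroups $\Phi[S]$ with $S\subseteq B$ and $|S|\le k$ generate $\Phi(V)$.
\item[(L2)] Let $H$ be a group, and for each such $S$ let $f_S:\Phi[S]\to H$ be a homomorphism. If these are compatible, meaning that $f_S$ restricts to $f_T$ whenever $T\subseteq S$, then they have a common extension to a homomorphism $\Phi(V)\to H$.
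\end{enumerate}
\end{definition}

Locality will be used through the following gluing lemma.

\begin{lemma}\label{l:glue}
Let $\Phi$ be $k$-local and let $U_0,\dots,U_k$ be the kernels of $k+1$ linearly independent functionals on a finite vector space $V$. Then the subgroups $\Phi(U_i)$ generate $\Phi(V)$. If $h_i:\Phi(U_i)\to H$ are homomorphisms such that $h_i$ and $h_j$ agree on $\Phi(U_i\cap U_j)$ for all $i,j$, then the $h_i$ have a common extension to $\Phi(V)$.
\end{lemma}

\begin{proof}
Choose a basis $B$ of $V$ containing distinct vectors $b_0,\dots,b_k$ such that $B\smallsetminus\{b_i\}$ spans $U_i$. A subset $S\subseteq B$ with $|S|\le k$ omits some $b_i$, and then $\Phi[S]\le\Phi(U_i)$. The first assertion now follows from (L1).

Define $f_S$ to be the restriction of $h_i$, for any $i$ with $b_i\notin S$. By hypothesis the choice of $i$ does not matter, so the $f_S$ are compatible, and (L2) provides an extension $f$. This agrees with $h_i$ on each $\Phi[S]$ with $S\subseteq B\smallsetminus\{b_i\}$ and $|S|\le k$. By (L1), these subgroups generate $\Phi(U_i)$.
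\end{proof}

\section{Finite presentation and residual finiteness}\label{s:criterion}

In this section we prove Theorem \ref{t:general}. We abbreviate $M_k$ and $Q_k$ to $M$ and $Q$, and put $G=\Phi(M)\rtimes Q$. The action of $q\in Q$ on $\Phi(M)$ is written $g\mapsto q\cdot g$, so $q\cdot\Phi(U)=\Phi(qU)$ for each subspace $U\le M$.

\medskip
\noindent{\em Notation:} $V_n<M$ is the space of polynomials of degree less than $n$, and $q_0=1$.

\subsection{The presentation}
Suppose $n\ge k$. The subspaces
\[
U_i=q_iV_n\qquad (0\le i\le k)
\]
are hyperplanes in $V_{n+1}$. Indeed $U_0$ is the kernel of the functional that reads the coefficient of $t^n$, and for $i\ge 1$ the subspace $U_i$ is the kernel of evaluation at the root of $q_i$. These $k+1$ functionals are linearly independent, because a polynomial in $V_n$ can take arbitrary values at $k\le n$ points. Thus Lemma \ref{l:glue} applies to them. Moreover,
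\begin{equation}\label{e:cap}
U_i\cap U_j=q_iq_jV_{n-1}\qquad (i\neq j).
\end{equation}

Let $\widetilde G$ be the quotient of the free product $\Phi(V_k)\ast Q$ by the relations
\begin{equation}\label{e:rels}
q_i\,g\,q_i^{-1}=q_i\cdot g\qquad (g\in\Phi(V_{k-1}),\ 1\le i\le k).
\end{equation}
The right-hand side lies in $\Phi(V_k)$ because $q_iV_{k-1}\le V_k$. It is enough to impose \eqref{e:rels} for $g$ in a generating set of $\Phi(V_{k-1})$, which is a retract of $\Phi(V_k)$. So if $\Phi(V_k)$ is finitely presented, then $\widetilde G$ is too, and part (1) of Theorem \ref{t:general} reduces to the following statement.

\begin{proposition}\label{p:pres}
The natural homomorphism $\pi:\widetilde G\to G$ is an isomorphism.
\end{proposition}

\begin{proof}
Let $Q^+$ be the monoid generated by $q_1,\dots,q_k$. Every finite subspace of $M$ is carried into some $V_n$ by an element of $Q^+$. Hence for each $g\in\Phi(M)$ there exist $q\in Q^+$ and $n$ with $q\cdot g\in\Phi(V_n)$. By Lemma \ref{l:glue}, for $n\ge k$ the group $\Phi(V_{n+1})$ is generated by the subgroups $q_i\cdot\Phi(V_n)$. It follows that $\pi$ is onto.

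We shall construct a left inverse to $\pi$. First we define homomorphisms $f_n:\Phi(V_n)\to\widetilde G$ for $n\ge k$, each extending the previous one, such that
\begin{equation}\label{e:equiv}
f_n(q_i\cdot g)=q_i\,f_n(g)\,q_i^{-1}\qquad (g\in\Phi(V_{n-1}),\ 0\le i\le k).
\end{equation}
For $n=k$ we take the natural map, and \eqref{e:equiv} holds by \eqref{e:rels}. Given $f_n$, define $h_i:\Phi(U_i)\to\widetilde G$ by
\[
h_i(q_i\cdot g)=q_i\,f_n(g)\,q_i^{-1}\qquad (g\in\Phi(V_n)).
\]
If $i\neq j$, then by \eqref{e:cap} each element of $\Phi(U_i\cap U_j)$ has the form $q_iq_j\cdot g$ with $g\in\Phi(V_{n-1})$. From \eqref{e:equiv} we get
\[
h_i(q_iq_j\cdot g)=q_i\,f_n(q_j\cdot g)\,q_i^{-1}=(q_iq_j)\,f_n(g)\,(q_iq_j)^{-1}.
\]
This is symmetric in $i$ and $j$, since $Q$ is abelian. Lemma \ref{l:glue} therefore provides a common extension $f_{n+1}$ of the $h_i$. It extends $h_0=f_n$, and the definition of the $h_i$ says precisely that it satisfies \eqref{e:equiv} with $n+1$ in place of $n$.

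The union of the $f_n$ is a homomorphism $f:\Phi(\F_p[t])\to\widetilde G$ with $f(q\cdot g)=qf(g)q^{-1}$ for all $q\in Q^+$. We extend it to $\Phi(M)$ by the formula
\[
f(g)=q^{-1}f(q\cdot g)\,q,
\]
where $q\in Q^+$ is such that $q\cdot g\in\Phi(\F_p[t])$. The value is unchanged if $q$ is replaced by a multiple, and any two elements of $Q^+$ have a common multiple. So $f$ is a well-defined homomorphism, and $f(q\cdot g)=qf(g)q^{-1}$ for all $q\in Q$ and $g\in\Phi(M)$. Together with the natural map $Q\to\widetilde G$, it defines a homomorphism $\sigma:G\to\widetilde G$. Finally, $\sigma\circ\pi$ fixes the generators of $\widetilde G$, so $\pi$ is injective.
\end{proof}

\subsection{Finite quotients}\label{s:rf}
Fix an irreducible quadratic polynomial $\rho\in\F_p[t]$. It is prime to the $q_i$, so the ring
\[
N_j:=M/\rho^jM\cong\F_p[t]/(\rho^j)
\]
is finite, and $\bigcap_j\rho^jM=0$. Let $P_j$ be the image of $Q$ in the finite group $N_j^\times$. The map $M\to N_j$ induces a homomorphism
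\[
\psi_j:G\to\Phi(N_j)\rtimes P_j .
\]

\begin{lemma}\label{l:survive}
If $g\in\Phi(M)$ is non-trivial, then $\psi_j(g)\neq 1$ for all large $j$.
\end{lemma}

\begin{proof}
We have $g\in\Phi(U)$ for some finite subspace $U<M$. For large $j$ the linear map $U\to N_j$ is injective, and hence so is $\Phi(U)\to\Phi(N_j)$.
\end{proof}

If $\Phi(N_j)$ is residually finite, then so is its finite extension $\Phi(N_j)\rtimes P_j$. The elements of $G$ that are not in $\Phi(M)$ survive in $Q\cong\Z^k$. This proves part (2) of Theorem \ref{t:general}. \qed

\section{Proof of Theorem \ref{t:main}}\label{s:main}

For a vector space $V$, let $\F_p[V]$ be the group algebra of its additive group, with basis $\{z^v\mid v\in V\}$, and let $I(V)$ be the augmentation ideal. Throughout this section,
\[
\Phi(V)=\St_5(\F_p[V]),\qquad K(V)=\ker\big(\Phi(V)\to\Phi(0)\big).
\]
We have two things to prove: that $\Phi$ is $2$-local, and that the groups $K(V)$ have bounded exponent but unbounded derived length.

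\subsection{Proof that $\Phi$ is $2$-local}
The next lemma is an instance of the method by which Rehmann and Soul\'e \cite{RS} and Krsti\'c and McCool \cite{KM} proved that Steinberg groups are finitely presented. We give the argument because we need to know how many letters occur in each relation.

\begin{lemma}\label{l:words}
Let $B$ be a set and $H$ a group. Suppose that elements $y_{ij}(w)\in H$ are given for $1\le i\neq j\le 5$ and all words $w$ of length $|w|\le 2$ in the free monoid on $B$. Consider the relations
\begin{align}
[y_{ij}(u),y_{kl}(v)]&=1 &&(j\neq k,\ i\neq l),\tag{C}\\
[y_{ij}(u),y_{jk}(v)]&=y_{ik}(uv) &&(i,j,k\text{ distinct}).\tag{P}
\end{align}
If {\rm (C)} holds when $|u|,|v|\le 1$ and {\rm (P)} holds when $|uv|\le 2$, then $y_{ij}(w)$ can be defined for all words $w$ so that {\rm (C)} and {\rm (P)} always hold.
\end{lemma}

\begin{proof}
We begin with two observations.

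\smallskip
(a) {\em Suppose that $y_{ij}(w)$ has been defined for $|w|\le d$, and that {\rm (P)} holds for non-empty $u,v$ with $|uv|\le d$. Then {\rm (C)} holds whenever $|u|,|v|\le d$.}

We argue by induction on $|u|+|v|$. By hypothesis and symmetry we may assume that $v=v_1v_2$ with $v_1,v_2$ non-empty. There is an index $m\notin\{i,j,k,l\}$, and $y_{kl}(v)=[y_{km}(v_1),y_{ml}(v_2)]$. By induction, $y_{ij}(u)$ commutes with both entries of this commutator.

\smallskip
(b) {\em Let $i,j,l,k$ be distinct, and suppose that
\[
a=y_{ij}(u),\quad b=y_{jl}(v),\quad c=y_{lk}(w),\quad e=y_{il}(uv),\quad f=y_{jk}(vw)
\]
are defined and satisfy {\rm (C)}. If $[a,b]=e$ and $[b,c]=f$, then $[a,f]=[e,c]$.}

Indeed $a$ commutes with $c$, while $f$ commutes with $e$ and $c$. So
\[
afa^{-1}=[aba^{-1},c]=[eb,c]=efe^{-1}[e,c]=[e,c]f .
\]

\smallskip
Now suppose that $d\ge 2$, that $y_{ij}(w)$ has been defined for $|w|\le d$, and that (P) holds for $|uv|\le d$. Let $\omega$ be a word of length $d+1$. If $\omega=uvw$ with $u,w$ non-empty, then (a) and (b) give
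\[
[y_{ij}(u),y_{jk}(vw)]=[y_{il}(uv),y_{lk}(w)]
\]
for all distinct $i,j,l,k$. Consider the commutators $[y_{ij}(\omega_1),y_{jk}(\omega_2)]$, where $\omega=\omega_1\omega_2$ with both factors non-empty. Taking $v$ empty shows that they do not depend on $j$, and then taking $v$ non-empty shows that they do not depend on the factorisation. We define $y_{ik}(\omega)$ to be their common value.

Observation (a) now applies with $d+1$ in place of $d$. It remains to verify (P) when one word is $\omega$ and the other is the empty word $\emptyset$. Write $\omega=\omega_1\omega_2$ as above. Applying (b) with $(u,v,w)=(\emptyset,\omega_1,\omega_2)$ gives $[y_{ij}(\emptyset),y_{jk}(\omega)]=y_{ik}(\omega)$. Applying it with $(u,v,w)=(\omega_1,\omega_2,\emptyset)$ gives $[y_{il}(\omega),y_{lk}(\emptyset)]=y_{ik}(\omega)$. The lemma follows by induction on $d$.
\end{proof}

\begin{proposition}\label{p:2local}
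The functor $\Phi(V)=\St_5(\F_p[V])$ is $2$-local.
\end{proposition}

\begin{proof}
Each element of $\Phi(V)$ involves only finitely many vectors, so $\Phi(V)$ is the union of the $\Phi(U)$ with $U$ finite.

Let $V$ be finite, with basis $B$, and let $\Lambda$ be the free associative ring with identity on $B$. The assignment $b\mapsto z^b$ defines an epimorphism $\Lambda\to\F_p[V]$, written $a\mapsto\bar a$. Its kernel is the ideal generated by
\begin{equation}\label{e:ring}
p,\qquad b^p-1,\qquad bb'-b'b\qquad (b,b'\in B).
\end{equation}
The Steinberg relations show that $\Phi(V)$ is generated by the elements $x_{ij}(1)$ and $x_{ij}(z^b)$, so (L1) holds.

For (L2), let $f_S:\Phi[S]\to H$, with $|S|\le 2$, be a compatible family. For a word $w$ of length at most $2$, define
\begin{equation}\label{e:y}
y_{ij}(w)=f_S(x_{ij}(\bar w)),
\end{equation}
where $S$ is any subset of $B$ with $|S|\le 2$ that contains the letters of $w$. Each relation in the hypothesis of Lemma \ref{l:words} involves at most two letters, so it is the image under some $f_S$ of a Steinberg relation. The lemma therefore provides elements $y_{ij}(w)$, for all words $w$, satisfying (C) and (P). By (P) and induction on length, \eqref{e:y} holds for every word $w$ in the letters of $S$.

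For fixed $i,j$ the elements $y_{ij}(w)$ commute, so $y_{ij}$ extends to a homomorphism from the additive group of $\Lambda$ to $H$. Clearly (C) then holds for all $u,v\in\Lambda$. So does (P): the subgroup $y_{ik}(\Lambda)$ is central in the group generated by $y_{ij}(\Lambda)$ and $y_{jk}(\Lambda)$, with abelian quotient, so both sides of (P) are bi-additive.

By (P), the additive group $\{a\in\Lambda\mid y_{ij}(a)=1\text{ for all }i\neq j\}$ is a two-sided ideal. Each of the elements \eqref{e:ring} involves at most two letters, so by \eqref{e:y} it lies in this ideal. Thus the maps $y_{ij}$ factor through $\F_p[V]$, and $x_{ij}(\bar a)\mapsto y_{ij}(a)$ defines a homomorphism $\Phi(V)\to H$. It extends each $f_S$, again by \eqref{e:y}.
\end{proof}

\subsection{Exponent and derived length}
It has long been known that a locally finite $p$-group of finite exponent need not be solvable \cite{BMW, razm}. For the groups $K(V)$ this can be checked directly.

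\begin{lemma}\label{l:exp}
For every $V$, the exponent of $K(V)$ divides $p^5$. If $V$ is finite, then $\Phi(V)$ is finite.
\end{lemma}

\begin{proof}
Write $R=\F_p[V]$ and $I=I(V)$. Since $(\sum c_vz^v)^p=\sum c_v$, we have $a^p=0$ for all $a\in I$. Hence $R$ is local, and each unit has the form $cu$ with $c\in\F_p^\times$, $u\in 1+I$ and $u^p=1$. It follows that all Steinberg symbols have finite order. If $V$ is finite, Theorem \ref{t:stein} now shows that $K_2(5,R)$ is finite, and therefore so is $\Phi(V)$.

Let $g\in K(V)$. Its image in $\SL_5(R)$ is $1+Y$, where $Y$ has entries in $I$. By the Cayley--Hamilton theorem, $Y^5=\sum_{i<5}a_iY^i$ with $a_i\in I$. Taking $p$-th powers in the commutative ring $R[Y]$, we get $Y^{5p}=0$. As $p^4\ge 5p$, we have $(1+Y)^{p^4}=1$, and so $h:=g^{p^4}$ lies in $K_2(5,R)\cap K(V)$.

By Theorem \ref{t:stein}, $h$ is a product of symbols
\[
\{cu,c'u'\}=\{c,c'\}\,\{c,u'\}\,\{u,c'u'\}.
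\]
The first factor on the right lies in $\Phi(0)$. The other two lie in $K(V)$ and have order dividing $p$. Since symbols are central, $h=h_0h_1$ with $h_0\in\Phi(0)$, $h_1\in K(V)$ and $h_1^p=1$. But then $h_0\in\Phi(0)\cap K(V)=1$, so $g^{p^5}=h_1^p=1$.
\end{proof}

\begin{lemma}\label{l:insol}
If $V$ is infinite, then $K(V)$ is not virtually solvable.
\end{lemma}

\begin{proof}
Finite quotients of $K(V)$ are $p$-groups, so it is enough to show that $K(V)$ is not solvable. It contains $x_{ij}(a)$ for all $a\in I(V)$ and $i\neq j$. By the Steinberg relations and induction, its $m$-th derived subgroup contains $x_{ij}(a_1a_2\cdots a_{2^m})$ for all $a_1,\dots,a_{2^m}\in I(V)$. Take $a_r=z^{b_r}-1$, where the vectors $b_r$ are linearly independent. The terms in the expansion of the product involve distinct basis elements of $\F_p[V]$, so the product is not zero.
\end{proof}

\subsection{Completing the proof}
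We take $k=2$, so that $M=M_2$, $Q=Q_2$ and $K=K(M)$. By Proposition \ref{p:2local}, Lemma \ref{l:exp} and Theorem \ref{t:general}, the group $\Phi(M)\rtimes Q$ is finitely presented. The subgroup $\G_p$ has finite index $|\Phi(0)|(p^2-1)^2$, and this proves (1).

The group $K$ is the directed union of the finite groups $K(U)$, with $U<M$ finite, and $\G_p/K$ is abelian. So (3) follows from Lemma \ref{l:exp}. Item (4) follows from Lemma \ref{l:insol}.

For (2) we use the maps $\psi_j$ of Section \ref{s:rf}. Since $N_1$ is a field with $p^2$ elements, the image of $Q_0$ in $N_j^\times$ lies in the $p$-group $1+\rho N_j$. Also $\psi_j(K)\le K(N_j)$, which is a finite $p$-group by Lemma \ref{l:exp}. Hence $\psi_j(\G_p)$ is a finite $p$-group. By Lemma \ref{l:survive}, each non-trivial element of $K$ survives in one of these quotients. The elements outside $K$ survive in $Q_0\cong\Z^2$, which is residually a finite $p$-group. \qed

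\section{Direct powers of superperfect groups}\label{s:powers}

Fix a group $A$. For a vector space $V$, give $V^*=\Hom(V,\F_p)$ its profinite topology and put
\[
\Phi_A(V)=C(V^*,A).
\]
A linear map $\lambda:V\to V'$ sends $g\in\Phi_A(V)$ to the function $\chi\mapsto g(\chi\circ\lambda)$. By compactness, a locally constant function on $V^*$ depends only on the restriction of its argument to some finite subspace. So $\Phi_A(V)$ is the union of the groups $\Phi_A(U)\cong A^{|U|}$ with $U\le V$ finite.

If $V$ is finite with basis $B$, we identify $V^*$ with $\F_p^B$. Then $\Phi_A[S]$ consists of the functions that depend only on the coordinates in $S$.

\subsection{Locality}
The following lemma is the familiar reason why the direct powers of a finitely generated perfect group need only logarithmically many generators; see \cite{WW} and, for generators defined by the digits of the index, \cite{binary}.

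\begin{lemma}\label{l:digits}
If $A$ is perfect and $B$ is a basis of a finite space $V\neq 0$, then the subgroups $\Phi_A[\{b\}]$, with $b\in B$, generate $\Phi_A(V)$.
\end{lemma}

\begin{proof}
For $Y\subseteq V^*$ and $a\in A$, let $a_Y$ be the function equal to $a$ on $Y$ and to $1$ elsewhere. Then $[a_Y,a'_{Y'}]=[a,a']_{Y\cap Y'}$. Consider the sets $Y$ such that $a_Y$ lies in the generated subgroup for all $a\in A$. As $A$ is perfect, this family is closed under intersection. It contains each set defined by fixing one coordinate, so it contains all singletons.
\end{proof}

Bridson \cite{concise} showed that the direct powers of a finitely presented superperfect group can be presented with polylogarithmically many relators. The next proposition is a statement of the same kind, in the form that Theorem \ref{t:general} requires.

\begin{proposition}\label{p:3local}
If $A$ is superperfect, then $\Phi_A$ is $3$-local.
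\end{proposition}

\begin{proof}
Lemma \ref{l:digits} gives (L1). We prove (L2) by induction on $|B|$; there is nothing to prove if $|B|\le 3$. Suppose $|B|\ge 4$ and let $(f_S)_{|S|\le 3}$ be a compatible family of maps to $H$. Fix $b\in B$, and put $B'=B\smallsetminus\{b\}$ and $D=\Phi_A[B']$. By induction, the $f_S$ with $S\subseteq B'$ extend to a homomorphism $f':D\to H$.

For $g\in D$ and $c\in\F_p$, let $g^{(c)}$ be the function that equals $g$ where the $b$-coordinate is $c$, and equals $1$ elsewhere. Then $\Phi_A(V)$ is the direct product of the $p$ subgroups $D^{(c)}\cong D$.

Let $E$ be the free product of the groups $\Phi_A[\{b'\}]$ with $b'\in B'$. The natural map $\theta:E\to D$ is onto, by Lemma \ref{l:digits}; let $L$ be its kernel. In the exact sequence
\[
H_2(D)\to L/[E,L]\to H_1(E),
\]
the last term vanishes because $A$ is perfect, and the first vanishes by the K\"unneth formula because $A$ is superperfect. So $L=[E,L]$.

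For each $c\in\F_p$, define $\phi_c:E\to H$ on the free factors by
\[
\phi_c(g)=f_{\{b,b'\}}(g^{(c)})\qquad (g\in\Phi_A[\{b'\}]).
\]
If $c\neq c'$, then the images of $\phi_c$ and $\phi_{c'}$ commute. Indeed, for $g\in\Phi_A[\{b'\}]$ and $g'\in\Phi_A[\{b''\}]$, the elements $\phi_c(g)$ and $\phi_{c'}(g')$ are the images under $f_{\{b,b',b''\}}$ of functions with disjoint supports. The pointwise product $\prod_c\phi_c$ is therefore a homomorphism. It equals $f'\circ\theta$, as one sees on each free factor. For $r\in L$ we deduce that
\[
\phi_c(r)=\prod_{c'\neq c}\phi_{c'}(r)^{-1},
\]
and this commutes with the image of $\phi_c$. Hence $\phi_c$ is trivial on $[E,L]=L$, and it induces a homomorphism $f_c:D\to H$.

The maps $f_c$ have commuting images, so $g^{(c)}\mapsto f_c(g)$ defines a homomorphism $f:\Phi_A(V)\to H$. By construction $f$ extends $f_{\{b,b'\}}$ for every $b'\in B'$. It therefore extends $f_S$ whenever $|S|\le 1$, and then for all $S$ by Lemma \ref{l:digits}.
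\end{proof}

\subsection{A homological obstruction}
From now on $p=k=3$, so that $X=M_3^*$ and $W(A)=\Phi_A(M_3)\rtimes Q_3$.

\begin{lemma}\label{l:obstruct}
If $i$ is the least positive integer with $H_i(A)\neq 0$, then $W(A)$ is not of type $\FP_i$.
\end{lemma}

\begin{proof}
Let $N=C(X,A)$. Suppose that $\Z$ has a free resolution over $\Z W(A)$ that is finitely generated up to degree $i$. Its $N$-coinvariants form a complex of modules over the Noetherian ring $\Z Q_3$ that computes $H_*(N)$. So $H_i(N)$ is a finitely generated $\Z Q_3$-module, with $r$ generators say.

By the K\"unneth formula and passage to the direct limit, $H_i(N)\cong C(X,H_i(A))$. There are infinitely many finite $Q_3$-orbits in $X$, because $X$ contains the finite invariant subsets $N_j^*$, whose sizes are unbounded. Choose $m>r$ such orbits. Summing a function over each of them gives a $Q_3$-invariant epimorphism $C(X,H_i(A))\to H_i(A)^m$. Thus the abelian group $H_i(A)^m$ can be generated by $r$ elements, which is impossible since $H_i(A)\neq 0$.
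\end{proof}

\subsection{Proof of Theorem \ref{t:powers}}
If $A$ is superperfect, then $W(A)$ is finitely presented by Proposition \ref{p:3local} and Theorem \ref{t:general}. In the coordinates $x_i=\chi(t^i)$ on $V_3^*$, the relations \eqref{e:rels} are those displayed in \eqref{e:explicit}. Finitely presented groups are of type $\FP_2$, so the converse follows from Lemma \ref{l:obstruct}. This proves (1).

The argument of Section \ref{s:rf} made no use of (L1) or (L2), so it proves (2) for every $A$.

Every law $w(x_1,\dots,x_n)$ of $A$ holds in $C(X,A)$, which contains all commutators of $W(A)$. Hence $w([x_1,y_1],\dots,[x_n,y_n])$ is a law of $W(A)$, and it is non-trivial if $w$ is. This proves (3).

Finally, suppose that $A$ is perfect. A solvable subgroup of $A^m$ projects to a proper subgroup of each factor, so its index is at least $2^m$. Since $W(A)$ contains $A^m$ for every $m$, it has no solvable subgroup of finite index. \qed

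\section{Sharpness and further questions}

\subsection{The rank of the abelian quotient}
One cannot simplify $\G_p$ by replacing $\Z^2$ with $\Z$. This is a standard consequence of a theorem of Bieri and Strebel.

\begin{proposition}
If a finitely presented group $G$ has a locally finite normal subgroup $N$ with $G/N\cong\Z$, then $G$ is virtually cyclic.
\end{proposition}

\begin{proof}
By \cite{BS}, $G$ is an HNN extension of a finitely generated subgroup of $N$. This subgroup is finite, so $G$ is virtually free. But $G$ has no non-abelian free subgroup.
\end{proof}

\subsection{Higher finiteness properties}
As $H_3(\SL_2(\F_5))\cong\Z/120$, Lemma \ref{l:obstruct} shows that $W(\SL_2(\F_5))$ is not of type $\FP_3$. We do not know whether a residually finite group of type $\FP_\infty$ that satisfies a non-trivial law must be virtually solvable.

\subsection{Torsion}
The groups $\G_p$, and the groups $W(A)$ with $A$ finite, are not virtually torsion-free. Is there a torsion-free example? By Theorem \ref{t:powers}, it would be enough to exhibit a non-trivial, torsion-free, virtually polycyclic group that is superperfect.

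\subsection{Amenability}
Being extensions of locally finite groups by abelian groups, $\G_p$ and $W(\SL_2(\F_5))$ are elementary amenable. They therefore leave untouched the question of whether every residually finite group that satisfies a non-trivial law is amenable (see \cite{CM}).

\end{document}
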